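\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}

\title[Finitely Presented Simple Groups for Manifolds]{On Finitely Presented Simple Groups for Manifolds and the Sierpi\'nski Carpet}
\author{Claude}
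\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Thompson's group $T$ is finitely presented, simple and dense in the group of orientation-preserving homeomorphisms of the circle.
We construct groups with these three properties in higher dimensions.
If $M$ is a closed orientable surface or a sphere of dimension $n\geq 2$, $n\neq4$, then $\Homeo_0(M)$ has a dense finitely presented simple subgroup.
More generally, this holds for every closed connected orientable PL manifold of such a dimension for which $\pi_1(\PL(M))$ is finitely generated.
The group for the $2$-sphere is also dense in the group of orientation-preserving homeomorphisms of the Sierpi\'nski carpet.
\end{abstract}

\maketitle

\section{Introduction}

Thompson's groups $T$ and $V$ are finitely presented and simple \cite{CFP}, and they are dense in the groups of orientation-preserving homeomorphisms of the circle and of all homeomorphisms of the Cantor space, respectively.
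Each of them is thus a model, described by a finite amount of data, of an uncountable simple group.

Similar models have recently been found for other spaces among the rearrangement groups of Belk and Forrest \cite{BF}.
Neretin proved that the Basilica rearrangement group is dense in the group of orientation-preserving homeomorphisms of the Basilica \cite{Ner}.
Tarocchi \cite{Tar} built a finitely generated dense subgroup $G_n$ of the homeomorphism group of each Wa\.zewski dendrite of finite order $n$, and showed that its commutator subgroup is dense, finitely generated and, for $n\geq4$, simple.
Perego and Tarocchi then proved that $G_n$ has type $F_\infty$ \cite{PT}.
In \cite{Tar} it is asked how far such density results extend, with the aim of replacing homeomorphism groups by countable groups in which one can compute.

All of these spaces are finitely ramified: they can be cut into small pieces by removing finitely many points.
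This is what allows Thompson-like homeomorphisms to be described by pairs of finite diagrams, and it fails for the Sierpi\'nski carpet and for all manifolds of dimension at least $2$.
To the best of our knowledge, no finitely presented simple dense subgroup was known for any of these spaces, even for the $2$-sphere.
This work provides such subgroups.
We write $\Homeo_0(M)$ for the identity component of the homeomorphism group of $M$, with the uniform topology, and $\PL(M)$ for the simplicial group of PL homeomorphisms.

\begin{maintheorem}
Let $M$ be a closed connected orientable PL manifold of dimension $n\geq2$ such that $\pi_1(\PL(M))$ is finitely generated.
Then $\Homeo_0(M)$ has a finitely presented simple subgroup $S_M$ that contains every PL homeomorphism with rational coefficients that is PL isotopic to the identity (Section~\ref{sec:S}).
If $n\neq4$, then $S_M$ is dense in $\Homeo_0(M)$ (Subsection~\ref{sub:dense}).

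For the $2$-sphere, $S_M$ also acts faithfully on the Sierpi\'nski carpet, as a dense subgroup of the group of orientation-preserving homeomorphisms (Subsection~\ref{sub:carpet}).
\end{maintheorem}

The hypothesis on $\pi_1(\PL(M))$ holds for all spheres (Remark~\ref{rmk:sphere}), closed surfaces \cite{Sco} and closed orientable Haken $3$-manifolds \cite{Hat}.
In dimension $4$ the group $S_M$ exists, but we do not prove that it is dense.
Like all finitely presented simple groups, $S_M$ has solvable word problem.

The Boone--Higman conjecture, recently proved in \cite{OAI}, says that every finitely generated group with solvable word problem embeds in a finitely presented simple group.
That statement says nothing about extending a given action on a manifold, and we do not use it.
The Main Theorem can be read as an embedding theorem of the same kind for the rational PL group, carried out inside $\Homeo_0(M)$.

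The group $S_M$ is obtained by enlarging the rational PL group twice, each time by new germs at one point.
After the background in Section~\ref{sec:background}, we describe this operation in Section~\ref{sec:germs}.
It is modeled on the finite germ extensions of Belk, Hyde and Matucci \cite{BHM}.
The first enlargement (Section~\ref{sec:G}) gives a finitely generated, recursively presented group $G$.
It stores infinitely many homeomorphisms in a single one, an idea that goes back to \cite{NN} and was used for homeomorphisms in \cite{CF,LRM}.
In Section~\ref{sec:pattern} we show that, up to finitely many, the relations of $G$ follow from the instances of one word.
This uses the theorems of Higman \cite{Hig} and Mihailova \cite{Mih}, with commutators serving as logical gates in the spirit of \cite{Bar}.
The second enlargement (Section~\ref{sec:S}) makes all of these instances consequences of finitely many relations.
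It combines endomorphic presentations \cite{Bart} with the doubling in Higman's ``rope trick'' \cite{Hig} and the infinite repetition trick of Mather \cite{Mat}.
The main difficulty is that the new generators satisfy infinitely many new relations, which must also be derived from finitely many.
A cocompact action near the singular point, prepared during the first enlargement, takes care of this.

\section{Background on PL Homeomorphisms}
\label{sec:background}

Throughout, $M$ is a closed connected oriented PL manifold of dimension $n\geq2$ such that $\pi_1(\PL(M))$ is finitely generated.
We realize $M$ as a subcomplex of a standard simplex and give it the Euclidean metric.
We write $I=[0,1]$ and $[a,b]=aba^{-1}b^{-1}$, and $F(\Sigma)$ is the free group on a set $\Sigma$.
For basic PL topology we refer to \cite{RS}.

\subsection{Rational Maps and Charts}

A PL map is \textbf{rational} if, locally, its domain is covered by finitely many simplices with rational vertices on which the map is affine with rational coefficients.
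The following standard perturbation argument (compare \cite{Bey}) transfers results of PL topology to rational maps.

\begin{lemma}
\label{lem:perturb}
Let $h\colon K\to K'$ be a PL homeomorphism between compact rational polyhedra that is rational on a rational subpolyhedron $L$.
Then $h$ is PL isotopic, relative to $L$, to rational homeomorphisms arbitrarily close to $h$.
If $K=K'=I^k\times M$ and $h$ preserves the first coordinate, these can be chosen to preserve it too.
\end{lemma}

\begin{proof}
Choose rational triangulations of $K$ and $K'$ for which $h|_L$ is a simplicial isomorphism between subcomplexes, and then subdivisions for which $h$ is simplicial.
Move each vertex of the subdivisions slightly inside its carrier, requiring that the vertices in $L$ and $h(L)$ still correspond under $h$ and, in the second case, that corresponding vertices have equal first coordinates.
This gives isomorphic subdivisions, hence a new simplicial homeomorphism that agrees with $h$ on $L$.
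The constraints are rational linear equations, so the new vertices can be taken rational.
For the isotopy, do the same with $\mathrm{id}\times h$ on $I\times K$, moving only the vertices over $1$.
\end{proof}

Let $\boldsymbol{B}$ be the group of rational homeomorphisms of $M$ that are PL isotopic to the identity.
The \textbf{support} of a homeomorphism is the closure of the set of points that it moves.
For a group $G$ of homeomorphisms, $\boldsymbol{G_V}$ is the subgroup of elements with support in $V$, and $\boldsymbol{G(q)}$ is the stabilizer of a point $q$.

A \textbf{chart} is an open subset of $M$ that is rationally homeomorphic to $\R^n$.
Charts form a basis of the topology.
By the Alexander trick, a rational homeomorphism with support in a chart $U$ is PL isotopic to the identity with compact support in $U$, so it lies in $B_U$.
The disc theorem and Lemma~\ref{lem:perturb} give the following facts, for a compact subset $K$ of a chart $U$.
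\begin{itemize}
\item[(C1)] In the coordinates of $U$, each rational affine map of positive determinant agrees on $K$ with an element of $B_U$.
\item[(C2)] If $V$ is a neighborhood of $q\in U$, some element of $B_U$ is trivial near $q$ and maps $K$ into $V$.
\end{itemize}
By (C1), $B_U$ can move $K$ into any non-empty open subset of $U$.
Since $M$ is connected, $B$ can move $K$ into any non-empty open subset of $M$.
Applying (C1) to generators of a free subgroup of $\mathrm{SL}_n(\Z)$, we also see that $B_U$ contains non-abelian free groups.

An orientation-preserving homeomorphism of $M$ is \textbf{almost rational} if it is rational outside a finite set.

\begin{lemma}
\label{lem:trans}
Let $G\geq B$ be a group of almost rational homeomorphisms and let $V$ be open and connected.
Then $G_V$ is transitive on the intersection of $V$ with any $G$-orbit.
\end{lemma}

\begin{proof}
Orbits are dense, so we may assume that $V$ is a chart.
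Let $g\in G$ and $q,gq\in V$, and choose a chart $Z$ with $q\in Z\subseteq V\cap g^{-1}V$.
Some $b\in B_Z$ moves $q$ to a point near which $g$ is affine in the coordinates of $V$, and some $a\in B_V$ agrees with $g$ near that point.
Then $(gb^{-1}g^{-1})ab$ lies in $G_V$ and maps $q$ to $gq$.
\end{proof}

\subsection{Fragmentation}

A \textbf{rational family} over $I^k$ is a rational homeomorphism $(s,u)\mapsto(s,h_s(u))$ of $I^k\times M$.
The next Lemma is the classical fragmentation device of \cite{HZ,Thu}.

\begin{lemma}
\label{lem:family}
Let $h$ be a rational family and let $\lambda_1,\dots,\lambda_m$ be a rational PL partition of unity subordinate to charts $Z_1,\dots,Z_m$.
If the entries of $\mathbf{s}=(s_1,\dots,s_m)$ are rational points of $I^k$ that are close enough to each other, then
\[ h_{\mathbf{s}}(u)=h_{\lambda_1(u)s_1+\dots+\lambda_m(u)s_m}(u) \]
is a rational homeomorphism of $M$.
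If two such tuples $\mathbf{s},\mathbf{s}'$ differ only in the $i$-th entry, then $h_{\mathbf{s}}^{-1}h_{\mathbf{s}'}\in B_{Z_i}$.
\end{lemma}

\begin{proof}
The family is bi-Lipschitz and $\sum\lambda_is_i$ has small Lipschitz constant, so $h_{\mathbf{s}}$ is injective.
It is surjective by invariance of domain.
Finally, $h_{\mathbf{s}}$ and $h_{\mathbf{s}'}$ agree wherever $\lambda_i$ vanishes.
\end{proof}

For $G\geq B$ and $V$ open, let $\boldsymbol{\Fr_G(V)}$ be the subgroup generated by the $G_U$, where $U$ ranges over the charts contained in $V$.

\begin{corollary}
\label{cor:frag}
Let $G\geq B$ and let $\mathcal{Z}$ be an open cover of an open set $V$.
\begin{enumerate}
\item A rational homeomorphism that is PL isotopic to the identity with compact support in $V$ lies in $\langle B_Z\mid Z\in\mathcal{Z}\rangle$. In particular, $B=\Fr_B(M)$.
\item $\Fr_G(V)\leq\langle G_Z\mid Z\in\mathcal{Z}\rangle$.
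\end{enumerate}
\end{corollary}

\begin{proof}
For (1), make the isotopy rational by Lemma~\ref{lem:perturb}.
Choose the $Z_i$ so that each one meeting its support lies in a member of $\mathcal{Z}$, and pass from $(0,\dots,0)$ to $(1,\dots,1)$ by small changes of one entry.
For (2), let $U\subseteq V$ be a chart.
The right-hand side contains $B_U$ by (1), and each element of $G_U$ is conjugate under $B_U$ into some $G_Z$.
\end{proof}

We will use the following identity twice. It underlies Epstein's simplicity criterion \cite{Eps}:
\begin{equation}
\label{eq:double}
[[a,d],b]=[a,b]\quad\text{whenever $dad^{-1}$ commutes with $b$.}
\end{equation}

\begin{lemma}
\label{lem:simple}
If $G\geq B$ is perfect and $G=\Fr_G(M)$, then $G$ is simple.
\end{lemma}

\begin{proof}
A non-trivial normal subgroup $N$ contains an element that moves some non-empty open set $V$ off itself.
By \eqref{eq:double} it contains $[G_V,G_V]$, and hence $[G_U,G_U]$ for every chart $U$.
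By Corollary~\ref{cor:frag}, $G$ is generated by elements whose supports are so small that any two of them commute or are supported in a common chart.
Thus $G/N$ is abelian, and so trivial.
\end{proof}

\subsection{Two Finiteness Statements}

\begin{lemma}
\label{lem:puncture}
For $p\in M$, the group $B_{M\setminus\{p\}}$ is generated by $\Fr_B(M\setminus\{p\})$ and finitely many further elements.
\end{lemma}

\begin{proof}
Let $\PL_c$ denote the simplicial group of compactly supported PL homeomorphisms.
By Corollary~\ref{cor:frag} and Lemma~\ref{lem:perturb}, the quotient of $B_{M\setminus\{p\}}$ by $\Fr_B(M\setminus\{p\})$ is the kernel of $\pi_0(\PL_c(M\setminus\{p\}))\to\pi_0(\PL(M))$.
By isotopy extension \cite{Hud}, this kernel is a quotient of the fundamental group of the space of PL embeddings of an $n$-ball in $M$.
Up to homotopy, this space fibers over $M$ with fiber $\PL_n$, the group of germs of PL homeomorphisms of $(\R^n,0)$.
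Now $\pi_1(M)$ is finitely generated and $\pi_1(\PL_n)\cong\pi_1(\mathrm{O}_n)$ is cyclic (see \cite{HW} and \cite[Essay V, \S5]{KS}).
\end{proof}

\begin{remark}
\label{rmk:sphere}
For a sphere, the restriction map from $\PL(S^n)$ to this space of embeddings has contractible fibers by the Alexander trick.
Hence $\pi_1(\PL(S^n))$ is finitely generated.
\end{remark}

The next Lemma is the only place where the hypothesis on $\pi_1(\PL(M))$ is used.

\begin{lemma}
\label{lem:loops}
Let $\Gamma\to\Homeo(M)$ be a homomorphism and let $\eta>0$.
Suppose that each $b\in B$ whose support has diameter at most $\eta$ is given a lift $\sigma(b)\in\Gamma$, in such a way that
\begin{itemize}
\item[(a)] $\sigma$ is a homomorphism on $B_Z$ for each set $Z$ of diameter at most $\eta$;
\item[(b)] $\sigma(B_Z)$ and $\sigma(B_{Z'})$ commute for disjoint charts $Z,Z'$ of diameter at most $\eta$.
\end{itemize}
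Let $\widetilde{B}$ be generated by the $\sigma(B_Z)$ for such charts $Z$.
Then $\widetilde{B}\to B$ is surjective and its kernel is finitely generated.
\end{lemma}

\begin{proof}
Surjectivity follows from Corollary~\ref{cor:frag}.
Fix a partition of unity as in Lemma~\ref{lem:family}, with charts of diameter at most $\eta/2$.
Given a rational family $h$, label each change $\mathbf{s}\to\mathbf{s}'$ of one entry by $\sigma(h_{\mathbf{s}}^{-1}h_{\mathbf{s}'})$.
By (a), the labels of successive changes of the same entry multiply to the label of the combined change.
Changing the entries $i$ and $j$ in either order gives the same product, by (a) if $Z_i$ meets $Z_j$ and by (b) otherwise.

For nearby rational $s,s'\in I^k$, let $c(s,s')$ be the product of the labels from $(s,\dots,s)$ to $(s',\dots,s')$.
The two observations above give $c(s,s')c(s',s'')=c(s,s'')$ for nearby $s,s',s''$.
Since $I^k$ is simply connected, the product of the $c(s,s')$ along a fine chain depends only on its endpoints.

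For $k=1$, this assigns a lift $\tilde{h}\in\widetilde{B}$ of $h_1$ to each rational isotopy $h$ with $h_0=\mathrm{id}$.
The labels do not change when $h$ is multiplied on the left by a fixed element, so concatenation of isotopies corresponds to multiplication in $\widetilde{B}$.
If $h$ is supported in a chart of diameter at most $\eta$, then $\tilde{h}=\sigma(h_1)$ by (a).
Thus every element of $\widetilde{B}$ has the form $\tilde{h}$, and the elements of the kernel come from loops.
By the case $k=2$ and Lemma~\ref{lem:perturb}, for a loop $h$ the element $\tilde{h}$ depends only on the class of $h$ in $\pi_1(\PL(M))$.
The kernel is therefore a quotient of a subgroup of this finitely generated abelian group.
\end{proof}

\section{Adding Germs at a Point}
\label{sec:germs}

From now on $p$ is a fixed point in the interior of an $n$-simplex of $M$, whose barycentric coordinates are algebraic and linearly independent over $\mathbb{Q}$.
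We write $M^*=M\setminus\{p\}$, so that $G_{M^*}$ consists of the elements of $G$ that are trivial near $p$.
The point $p$ lies in no rational affine subspace of dimension less than $n$.
Hence every element of $B$ is affine near $p$, and $B(p)=B_{M^*}$.

\begin{proposition}
\label{prop:germs}
Let $G\geq B$ be a group of almost rational homeomorphisms.
Let $P$ be a group of homeomorphisms fixing $p$ such that
\[ G(p)\leq P,\qquad P_{M^*}=G_{M^*},\qquad P=G_{M^*}P_\Omega\ \text{ for some chart }\Omega\ni p, \]
and let $H=\langle G,P\rangle$.
\begin{enumerate}
\item $P=G_{M^*}P_V$ for every neighborhood $V$ of $p$.
\item If $V$ is a neighborhood of $p$, $g_0\in G$ and $g_0V\cap V=\emptyset$, then $H$ is the quotient of $G*_{G(p)}P$ by the relations $[P_V,g_0P_Vg_0^{-1}]=1$.
\item For $V$ open, $H_V$ is generated by $G_V$ and $\Fr_H(V)$. If $V$ is connected and contains $p$, then $H_V=\langle G_V,P_V\rangle$.
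\item $H(p)=H_{M^*}P$.
\end{enumerate}
\end{proposition}

\begin{proof}
Given $u\in P_\Omega$, use (C2) to find $b\in B_{M^*}$ with $bub^{-1}\in P_V$.
This conjugate has the same germ at $p$ as $u$, which proves (1).

Let $\Gamma$ be the group described in (2), which maps onto $H$.
For $q=gp$ with $g\in G$, the subgroup $P^q=gPg^{-1}$ of $\Gamma$ depends only on $q$, contains $G(q)$ and acts faithfully on $M$.
Since $M^*$ is connected, $G$ is $2$-transitive on $Gp$ by Lemma~\ref{lem:trans}.
So, for $q\neq q'$, elements of $P^q$ and $P^{q'}$ commute in $\Gamma$ if they are supported close enough to $q$ and $q'$, respectively.

Call \emph{normal form} a product $gu_1\cdots u_k$, where $g\in G$, $u_i\in P^{q_i}$ and the sets $\supp(u_i)\cup\{q_i\}$ are pairwise disjoint.
In a normal form, the supports can be shrunk to arbitrarily small neighborhoods of the $q_i$.
Indeed, by (1) we can write $u_i=hu_i'$, with $h\in G$ and $u_i'\in P^{q_i}$ supported near $q_i$.
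For $j\neq i$, the element $h$ lies in $G(q_j)\leq P^{q_j}$ and its support misses that of $u_j$.
Thus it commutes with $u_j$ and can be absorbed in $g$.
In particular, we may assume that the $u_i$ commute.

The set of elements with a normal form is clearly closed under right multiplication by $G$.
To multiply by an element of $P$, write it as $uh$, where $h\in G$ and the support of $u\in P$ avoids every $q_i\neq p$.
Then shrink the $u_i$, and merge $u$ with the factor at $p$ if there is one.
Hence every element of $\Gamma$ has a normal form.

If $gu_1\cdots u_k$ acts trivially near $q_i$, then $g\in G(q_i)$ and $gu_i\in P^{q_i}$ is trivial near $q_i$.
It follows that $u_i\in G$, so this factor can be absorbed in $g$.
In particular, the kernel of $\Gamma\to H$ lies in $G$, which proves (2).

For the same reason, an element of $H_V$ has a normal form with all $q_i\in V$.
After shrinking, each $u_i$ is supported in a chart inside $V$, and $g\in G_V$.
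If $V$ is connected and contains $p$, then $u_i$ is conjugate under $G_V$ into $P_V$ by Lemma~\ref{lem:trans}.
This proves (3).

Finally, suppose that a normal form fixes $p$, and shrink it so that the factors with $q_i\neq p$ are trivial near $p$.
Then $g\in G(p)$, so the germ of the product at $p$ is that of an element of $P$.
This proves (4).
\end{proof}

\section{A Finitely Generated Overgroup}
\label{sec:G}

In this Section we carry out the first enlargement.
The resulting group $G$ must contain a certain group $J$ that will later be built from a presentation of $G$.
To avoid circularity, we first list all possible candidates for $J$, and then embed all of them in $G$.
We write $\FF=F(x,y)$.

\subsection{Patterns and Their Groups}

\begin{definition}
A \textbf{pattern} consists of a finite alphabet $\Sigma$, a word $W(t_1,\dots,t_k)\in F(\Sigma)*F(t_1,\dots,t_k)$ and tuples $\mathbf{m}_1,\dots,\mathbf{m}_r\in F(\Sigma)^k$.
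Its \textbf{instances} are the elements $W(\mathbf{m})\in F(\Sigma)$, for $\mathbf{m}\in\langle\mathbf{m}_1,\dots,\mathbf{m}_r\rangle$.
\end{definition}

Given a pattern, let $F$ be the free group on $\Sigma$ and on the further letters
\[ t_1,\dots,t_k,\quad c_1,\dots,c_r,\quad e_0,e_1,e_2. \]
Let $h\mapsto\mathbf{m}_h$ be the homomorphism $F(c_1,\dots,c_r)\to F(\Sigma)^k$ given by $c_i\mapsto\mathbf{m}_i$.
Write $\mathbf{t}=(t_1,\dots,t_k)$ and put
\[ w_h=W(\mathbf{m}_h\mathbf{t})\,he_0h^{-1},\qquad C=\langle w_h\mid h\in F(c_1,\dots,c_r)\rangle\leq F. \]

Membership in $C$ is decidable, uniformly in the pattern.
Indeed, the retraction of $F$ onto $F(e_0,c_1,\dots,c_r)$ that kills the other letters sends the $w_h$ to the elements $he_0h^{-1}$, which form a basis of the normal closure of $e_0$.
To test an element of $F$, express its image in this basis if possible, and compare the element with the corresponding product of the $w_h$.

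Consider the following automorphisms of $F$, each of which fixes the letters that are not mentioned:
\begin{itemize}
\item for each $i$, the map $\mathbf{t}\mapsto\mathbf{m}_i\mathbf{t}$, $e_0\mapsto c_ie_0c_i^{-1}$;
\item for each letter $a\neq e_1$, the map $e_1\mapsto e_1a$;
\item the map $e_2\mapsto e_2e_1$.
\end{itemize}
Call them $\phi_1,\dots,\phi_m$.
The $w_h$ form a single orbit of the group that they generate.
The \textbf{group of the pattern} is the direct power $J=(F*_CF)^m$.

\begin{lemma}
\label{lem:J}
There are a free group $\Phi$ of finite rank, an action of $\FF$ on $\Phi$ by automorphisms, a finite union $\mathcal{R}\subseteq\Phi$ of orbits and an epimorphism $\pi\colon\Phi\to F(\Sigma)$ such that
\begin{enumerate}
\item $J=\Phi/\langle\!\langle\mathcal{R}\rangle\!\rangle$;
\item $\pi(\mathcal{R})$ consists of $1$ and of all instances of the pattern;
\item $J$ is generated by the elements $j^{-1}(v\cdot j)$, for $j\in J$ and $v\in\FF$.
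\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bar{F}$ be a copy of $F$, and let each $\phi_i$ act on both factors of $F*\bar{F}$.
Let $\Phi$ be the free product of $m$ copies of $F*\bar{F}$.
Let $x$ permute the copies cyclically, and let $y$ act on the $i$-th copy by $\phi_i$.
Every $\phi_i$ is then induced on every copy by a conjugate of $y$.
Let $\mathcal{R}$ consist of the orbit of $w_1\bar{w}_1^{-1}$ and the orbits of the commutators of letters from distinct copies.
This gives (1).
Let $\pi$ be the identity on the letters of $\Sigma$ in the first copy of $F$, and let it kill all other letters.
This gives (2).
Finally, every letter of $F$ has the form $e_1^{-1}\phi_i(e_1)$ or $e_2^{-1}\phi_i(e_2)$, which gives (3).
\end{proof}

Now enumerate all patterns effectively, and let $(F_i,C_i)$ be the corresponding pairs.
Embed the free product of the $F_i$ in $\FF$ by sending its letters to the elements $y^lxy^{-l}$, $l\geq0$.
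Let $\boldsymbol{C_\infty}\leq\FF$ be generated by the $C_i$.
This subgroup has infinite index and decidable membership problem, and $C_\infty\cap F_i=C_i$.

Let $\boldsymbol{N}$ be the free group on the set $\FF/C_\infty$, with the natural action of $\FF$, and let $s\in N$ be the letter of the trivial coset.
Then $N\rtimes\FF=\langle\FF,s\mid[s,C_\infty]=1\rangle$, and Britton's Lemma gives
\begin{equation}
\label{eq:doubles}
F_i*_{C_i}F_i\cong\langle F_i,sF_is^{-1}\rangle\leq N\rtimes\FF.
\end{equation}

\subsection{A Configuration of Cubes}
\label{sub:cubes}

For $z\in\Z^n$ let $D_z=z+[-\frac1{10},\frac1{10}]^n$, and let $\mathbf{e}_1,\dots,\mathbf{e}_n$ be the standard basis of $\R^n$.
Let $\chi\colon\R\to\R$ be equal to $l$ on $[l-\frac14,l+\frac14]$ for each $l\in\Z$, and affine in between.
We let $\FF$ act on $\R^n$ by
\[ x(u)=u+3\chi(u_2)\mathbf{e}_1,\qquad y(u)=u+3\chi(u_1)\mathbf{e}_2. \]
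These maps permute the cubes $D_z$ by translations.
We identify $\Z^2$ with $\Z^2\times\{0\}$.
If $|a|\leq|b|\neq0$ and $l\neq0$, then $|a+3lb|\geq2|l||b|$.
By ping-pong, the points $(a,b)$ with $|a|=|b|\neq0$ therefore have free and pairwise distinct $\FF$-orbits.
Put $z_1=(1,1)$, $z_2=(1,-1)$, $z_3=(-1,-1)$, $z_4=(-1,1)$ and
\[ O_1=\bigsqcup_{l\geq1}\FF(lz_1),\qquad O_2=\FF z_2,\qquad O_3=\bigsqcup_{l\geq1}\FF(lz_3),\qquad O_4=\FF z_4. \]
Let $O$ be the union of these four sets, and give the point $v(lz_i)\in O$ the \textbf{label} $v\in\FF$.
The estimate above bounds the length of the label in terms of the point, so $O$ and the labels are computable.

We need three more kinds of rational homeomorphisms of $\R^n$.
\begin{itemize}
\item Let $\theta(u)=u+\psi(u)(\mathbf{e}_1+\mathbf{e}_2)$, where
\[ \psi(u)=\operatorname{sgn}(u_1+u_2)\max\bigl\{0,\min\{1,\ 2-4|u_1-u_2|,\ 2|u_1+u_2|-1\}\bigr\}. \]
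This is a homeomorphism because $\psi$ is non-decreasing in the direction $\mathbf{e}_1+\mathbf{e}_2$.
It translates $D_{lz_i}$ to $D_{(l+1)z_i}$ for $i\in\{1,3\}$ and $l\geq1$.
It fixes $D_0$ and all other $D_z$ with $z\in O$ pointwise.
\item For $i\neq k$, let $\kappa_{ik}(u)=u+\max\{0,\operatorname{dist}(u_k,\Z)-\frac1{10}\}\mathbf{e}_i$.
These maps fix all cubes pointwise.
\item Fix a rational homeomorphism supported in $(-\frac12,\frac12)^n$ that moves $D_0$ off itself.
Let $\mu$ be the product of its translates by all $z\in\Z^n\setminus(O\cup\{0\})$.
\end{itemize}
We call $x,y,\theta,\mu$ and the $\kappa_{ik}$ the \textbf{basic maps}.

\begin{lemma}
\label{lem:cocompact}
The group generated by the basic maps can move every point of $\R^n$ into $(-2,2)^n$.
\end{lemma}

\begin{proof}
A cube $D_z$ with $z\in O_i$ can be moved to $D_{z_i}$ using $x,y$ and $\theta$.
The points of the remaining cubes other than $D_0$ are moved outside of all cubes by $\mu$.
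If $u$ lies in no cube, then $\operatorname{dist}(u_k,\Z)>\frac1{10}$ for some $k$.
The maps $\kappa_{ik}$ move $u$ by positive steps of length at most $\frac25$, so their powers bring each $u_i$ with $i\neq k$ into $(\frac1{10},\frac9{10})$.
A power of some $\kappa_{ki}$ then does the same for $u_k$.
\end{proof}

We now move this configuration to $M$.
In affine coordinates around $p$, choose a computable sequence of rational cubes shrinking to $p$, each in the interior of the previous one.
Let $\Omega$ be the interior of the first.
Mapping shell to shell, we obtain a computable rational homeomorphism from $\Omega\setminus\{p\}$ to $\R^n\setminus\frac12D_0$ that sends $p$ to infinity.
We use it to regard each homeomorphism of $\R^n$ that is trivial on $D_0$, and in particular each basic map, as a homeomorphism of $M$ that fixes $p$ and has support in $\Omega$.
Let $U_i\subseteq M$ be the interior of $D_{z_i}$.

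\begin{definition}
Let $K$ be a group on which $\FF$ acts by automorphisms, and let $\rho\colon K\to\Homeo(M)_{U_i}$ be a homomorphism.
The \textbf{twisted repetition} of $\rho$ is the homomorphism $\rho^{(i)}\colon K\to\Homeo(M)$ defined as follows.
If $z\in O_i$ has label $v$, then $\rho^{(i)}(k)$ acts on $D_z$ as the translate of $\rho(v^{-1}\cdot k)$.
Elsewhere it acts trivially.
\end{definition}

It is immediate from the definition that
\begin{align}
v\,\rho^{(i)}(k)\,v^{-1}&=\rho^{(i)}(v\cdot k)&&\text{for }v\in\FF,\label{eq:twist}\\
\rho^{(i)}(k)&=\rho(k)\cdot\theta\rho^{(i)}(k)\theta^{-1}&&\text{for }i\in\{1,3\},\label{eq:swindle}
\end{align}
and that the two factors in \eqref{eq:swindle} are supported inside and outside of $U_i$, respectively.
Moreover, $\rho^{(i)}(k)$ commutes with $\mu$ and the $\kappa$'s, and also with $\theta$ if $i\in\{2,4\}$.

\subsection{The Group \texorpdfstring{$G$}{G}}

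The cubes indexed by $O_1$ and $O_2$ are reserved for Section~\ref{sec:S}.
We use the others now.

Let $Q$ be the free group on the set of basic maps, with trivial $\FF$-action, and choose an embedding $\nu\colon Q\to B_{U_4}$.
From now on, we replace each basic map $\gamma$ with $\gamma\nu^{(4)}(\gamma)$, keeping its name.
This does not affect Lemma~\ref{lem:cocompact}, nor the identities above for $i\leq3$.
It ensures that each non-trivial element of $Q$ acts non-trivially on every cube indexed by $O_4$.

Next, choose disjoint open rational cubes $Z,Z'\subseteq U_3$.
Let $\beta_0,\beta_1,\dots$ be an effective list of all elements of $B_Z$, and let $\xi,\xi'\in B_{Z'}$ generate a free group of rank two.
List the basis of $N$ effectively as $s_0,s_1,\dots$, and define an embedding
\[ \omega\colon N\to B_{U_3},\qquad \omega(s_l)=\beta_l\cdot\xi^l\xi'\xi^{-l}. \]

\begin{definition}
Let $\boldsymbol{\Lambda}$ be the group generated by the basic maps and $\omega^{(3)}(s)$.
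We put $\boldsymbol{P_0}=\langle B(p),\Lambda\rangle$ and $\boldsymbol{G}=\langle B,\Lambda\rangle$.
\end{definition}

The elements of $\Lambda$ are rational on $M^*$ and supported in $\Omega$, so those that are trivial near $p$ belong to $B$.
Moreover, $\Lambda$ normalizes $B(p)$.
Indeed, given $\gamma\in\Lambda$ and $b\in B(p)$, by (C2) there is $c\in B_{\Omega\setminus\{p\}}$ such that $c\gamma c^{-1}$ and $b$ have disjoint supports.
Then $\gamma$ conjugates $b$ in the same way as $[\gamma,c]\in B_{\Omega\setminus\{p\}}$ does.
Hence $P_0=B(p)\Lambda$, and Proposition~\ref{prop:germs} applies to the pair $(B,P_0)$.

\begin{proposition}
\label{prop:G}
The group $G$ consists of almost rational homeomorphisms, equals $\Fr_G(M)$ and has the following properties.
\begin{enumerate}
\item If $V$ is open and relatively compact in a chart $U$, then there is a finitely generated group $A$ with $G_V\leq A\leq G_U$.
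\item $G$ is finitely generated and recursively presented.
\item The group of every pattern embeds in $G_V$, for every non-empty open set $V$.
\item $G(p)=G_{M^*}\Lambda$, and $G_{M^*}$ is generated by $\Fr_G(M^*)$ and finitely many further elements.
\end{enumerate}
\end{proposition}

\begin{proof}
The first two assertions are clear from the generators.

(1) After conjugating and enlarging $V$, we may assume that $V$ is a chart containing $p$.
By Proposition~\ref{prop:germs}(3), $G_V=\langle B_V,(P_0)_V\rangle$.
The group $(P_0)_V$ maps onto the finitely generated group $P_0/B(p)$, with kernel contained in $B_V$.
So it suffices to place $B_V$ in a finitely generated subgroup of $G_U$.
By \eqref{eq:twist} and \eqref{eq:swindle}, $\Lambda$ contains $\omega^{(3)}(N)$ and $\omega(N)$.
Thus $\langle\Lambda,\xi,\xi'\rangle\leq G_\Omega$ contains $B_Z$.
Conjugate this finitely generated group into $G_U$ by an element of $B$, and then by an element of $B_U$ so that the image of $Z$ contains $V$.

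(2) Finite generation follows from (1), Corollary~\ref{cor:frag} and the compactness of $M$.

Rational homeomorphisms of $M$ are given by finite data, and they can be composed and compared effectively.
The elements of $B$ can be listed by searching for rational isotopies, and those of $B(p)$ can be listed because $p$ is computable.
The generators of $\Lambda$ are computable on compact subsets of $M^*$, so their action by conjugation on $B(p)$ is computable.

Using this action and the identities of Subsection~\ref{sub:cubes}, any word in the generators of $\Lambda$ can be effectively rewritten as
\[ b\cdot\omega^{(3)}(k)\cdot q,\qquad b\in B(p),\ k\in N,\ q\in Q. \]
Looking at the cubes indexed by $O_4$ and then at those indexed by $O_3$, we see that this element is trivial near $p$ if and only if $q=1$ and $k=1$.
In that case it equals $b$.
We thus have recursively enumerable presentations of $B$ and $P_0$.

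If $V$ is a small open rational cube around $p$, then $(P_0)_V$ is generated by the recursively enumerable set $B(p)\cap B_V$ and finitely many further elements.
Proposition~\ref{prop:germs}(2) now gives a recursively enumerable presentation of $G$ on countably many generators.
So the relations among any finitely many elements of $G$ can be listed.

(3) By \eqref{eq:twist} and the proof of (2), the group $\langle x,y,\omega^{(3)}(s)\rangle\leq G_\Omega$ is isomorphic to $N\rtimes\FF$.
Conjugate it into finitely many disjoint open subsets of $V$ and use \eqref{eq:doubles}.

(4) This follows from parts (3) and (4) of Proposition~\ref{prop:germs} and Lemma~\ref{lem:puncture}.
\end{proof}

\subsection{From Local to Global Relations}

\begin{proposition}
\label{prop:global}
Let $A\leq G$ be a finitely generated subgroup that contains $G_V$ for some non-empty open set $V$.
Then $G$ is presented by the relations of $A$ together with finitely many further generators and relations.
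\end{proposition}

\begin{proof}
Extend a finite generating set of $A$ to a finite generating set $X$ of $G$.
Let $\Gamma$ be the group generated by $X$ subject to the relations of $A$.
We will repeatedly impose on $\Gamma$ finitely many relations that hold in $G$, until $\Gamma\to G$ becomes an isomorphism.

Cover $M$ by finitely many $B$-translates $V_i$ of $V$, and choose an open cover by sets $V_i'$ with $\overline{V_i'}\subseteq V_i$.
Conjugating the inclusion $G_V\leq A\leq\Gamma$, we obtain homomorphisms $\sigma_i\colon G_{V_i}\to\Gamma$ that lift the inclusions in $G$.
For each $a\in X^{\pm1}\cup\{1\}$ and all $i,j$, cover $\overline{V_i'}\cap a^{-1}\overline{V_j'}$ by finitely many open sets $Z$, each relatively compact in a chart contained in $V_i\cap a^{-1}V_j$.
Impose the relations
\[ a\sigma_i(g)a^{-1}=\sigma_j(aga^{-1})\qquad(g\in G_Z). \]
Both sides are homomorphisms in $g$, so finitely many relations suffice by Proposition~\ref{prop:G}(1).

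By Lebesgue's Lemma, there is $\eta>0$ with the following property.
Each set $Z$ of diameter at most $\eta$ lies in some $V_i'$, and the restriction $\sigma$ of $\sigma_i$ to $G_Z$ does not depend on the choice of such an $i$.
By induction on the length of $w\in\Gamma$, we also have
\begin{equation}
\label{eq:equivariant}
w\sigma(g)w^{-1}=\sigma(wgw^{-1})
\end{equation}
whenever the support of $g$ is small enough in terms of $w$.
If $Z$ is a chart, then $G_Z$ is generated by elements with arbitrarily small supports.
Hence \eqref{eq:equivariant} shows that $\sigma(G_Z)$ and $\sigma(G_{Z'})$ commute for disjoint charts $Z,Z'$ of diameter at most $\eta$.
By Lemma~\ref{lem:loops}, after imposing finitely many more relations, the restrictions of $\sigma$ to the groups $B_Z$ for such charts extend to a homomorphic lift $\sigma\colon B\to\Gamma$.

Let $Z\ni p$ be a chart and let $g_0\in B$ be such that $Z$ and $g_0Z$ are disjoint and have diameter at most $\eta$.
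We take $Z$ so small that \eqref{eq:equivariant} holds for $w=\sigma(g_0)$ and all $g\in G_Z$.
Given $b\in B(p)$ and $u\in(P_0)_Z$, write $u=hu'$, where $h\in B(p)\cap B_Z$ and $u'$ is supported very close to $p$.
By \eqref{eq:equivariant}, $\sigma(u')$ commutes with $\sigma(b)$, so $\sigma(u)$ conjugates $\sigma(b)$ into $\sigma(B(p))$.
Thus $\sigma(B(p))\,\sigma((P_0)_Z)$ is a subgroup of $\Gamma$.
It maps onto $P_0$, and it does so injectively because $bu=1$ forces $u\in B_Z$.

We have lifted $B$ and $P_0$, compatibly on $B(p)$, and the commutation relations of Proposition~\ref{prop:germs}(2) hold for the lifts.
Hence these lifts extend to a section $G\to\Gamma$.
It remains to identify each element of $X$ with its image under this section.
\end{proof}

\section{Encoding Relations in a Pattern}
\label{sec:pattern}

In this Section we design a word that tests whether a proposed relation is true.
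It returns that relation if the test succeeds, and the identity otherwise.

\begin{proposition}
\label{prop:pattern}
Let $U$ be a chart and let $A=\langle\Sigma_0\rangle$ be a finitely generated subgroup of $G_U$.
There is a pattern whose alphabet $\Sigma\supseteq\Sigma_0$ represents elements of $G_U$, such that
\begin{enumerate}
\item every instance of the pattern is trivial in $G$;
\item every relation of $A$ follows from the instances and finitely many further relations that hold in $G$.
\end{enumerate}
\end{proposition}

\begin{proof}
The translates of $U_1$ under $\FF\leq G_\Omega$ are pairwise disjoint.
By conjugation, $G_U$ therefore contains free groups of any finite rank under which some non-empty open set has pairwise disjoint translates.
After a further conjugation in $B_U$, this set contains any given compact subset of $U$.
In particular, there is $\zeta\in G_U$ such that the groups $\zeta^iA\zeta^{-i}$, $i\in\Z$, have pairwise disjoint supports.
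Let $\Sigma_1=\Sigma_0\cup\{\zeta\}$ and $A_1=\langle\Sigma_1\rangle$.
For $\mathbf{f}=(f_1,\dots,f_4)$, put
\[ R(\mathbf{f})=[f_1,f_2][f_3,f_4]. \]

\emph{Step 1: it suffices to derive the relations $R(\mathbf{f})=1$, with $\mathbf{f}\in F(\Sigma_1)^4$, that hold in $A_1$.}
Assume that these hold.
They include the relations saying that the subgroups $\zeta^i\langle\Sigma_0\rangle\zeta^{-i}$ commute with each other.
The relators of $A$ have finitely generated image in the abelianization of $F(\Sigma_0)$.
So, after imposing finitely many of them, we only need to derive relators of the form $w=[a_1,b_1]\cdots[a_k,b_k]$ with $a_i,b_i\in F(\Sigma_0)$.

We use a computation from \cite{BIP}.
Write ${}^ig=\zeta^ig\zeta^{-i}$, and let $v_i=[a_{i+1},b_{i+1}]\cdots[a_k,b_k]$ and $u=\prod_{i=0}^{k-1}{}^iv_i$.
The commutation relations give $[u,\zeta]=w\prod_{i=1}^k{}^i[a_i,b_i]^{-1}$, and hence
\[ w=[u,\zeta]\Bigl[\prod_{i=1}^k{}^ia_i,\ \prod_{i=1}^k{}^ib_i\Bigr]. \]
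The right-hand side has the form $R(\mathbf{f})$ and is trivial in $A_1$, so $w=1$ follows.

\emph{Step 2: reduction to equalities in a free group.}
The group $A_1$ is recursively presented by Proposition~\ref{prop:G}(2).
By Higman's theorem \cite{Hig}, it embeds in a finitely presented group $E=\langle Y\mid\rho_1,\dots,\rho_l\rangle$, where we may assume that $\Sigma_1\subseteq Y$.
The group
\[ L=\{(g,g')\in F(Y)\times F(Y)\mid g=g'\text{ in }E\} \]
is generated by the finitely many pairs $(a,a)$, $a\in Y$, and $(\rho_i,1)$ \cite{Mih}.
Clearly $R(\mathbf{f})$ is trivial in $A_1$ if and only if there is $(g,g')\in L$ such that
\begin{equation}
\label{eq:test}
R(\mathbf{f})^{-1}g=1\quad\text{and}\quad g'=1\quad\text{in }F(Y).
\end{equation}

\emph{Step 3: the test.}
Choose a homomorphism $\tau\colon F(Y)\to G_U$ and a chart $Z\subseteq U$ such that $\tau(g)Z\cap Z=\emptyset$ for all $g\neq1$.
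Choose $\alpha,\beta\in B_Z$ such that $\delta=[[\alpha,\beta],\beta]$ is non-trivial.
Then $\delta$ moves some non-empty open set off itself.
After conjugating all of these data by an element of $B_U$, we may assume that $\delta$ moves the union of the supports of the elements of $\Sigma_1$ off itself.
Thus the finitely many relations
\begin{equation}
\label{eq:displace}
[\delta a\delta^{-1},a']=1\qquad(a,a'\in\Sigma_1)
\end{equation}
hold in $G$.
Let $\Sigma$ consist of $\Sigma_1$ and of new letters for $\alpha$, $\beta$ and the elements $\tau(a)$, $a\in Y$.
We regard $\delta$ and the elements $\tau(g)$ as words in $\Sigma$.
Put
\[ d(u,u')=\bigl[[\alpha,u\beta u^{-1}],\,u'\beta u'^{-1}\bigr]. \]
If $g=g'=1$ in $F(Y)$, then $d(\tau g,\tau g')$ equals $\delta$ in $F(\Sigma)$.
Otherwise it is trivial in $G$, since one of the two commutators involves elements with disjoint supports.

\emph{Step 4: the pattern.}
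Let
\[ W(t_1,\dots,t_{10})=[[t_1,d],t_2]\,[[t_3,d],t_4],\quad\text{where }d=d\bigl(R(t_5,\dots,t_8)^{-1}t_9,\ t_{10}\bigr). \]
The tuples $(\mathbf{f},\tau\mathbf{f},\tau g,\tau g')$, with $\mathbf{f}\in F(\Sigma_1)^4$ and $(g,g')\in L$, form a finitely generated subgroup of $F(\Sigma)^{10}$.
Its generators and $W$ define a pattern.

If \eqref{eq:test} fails, then $d$ is trivial in $G$, and so is the corresponding instance.
If \eqref{eq:test} holds, then $d$ is the word $\delta$.
By \eqref{eq:double}, the instance is then equal to $R(\mathbf{f})$ modulo the relations \eqref{eq:displace}, and $R(\mathbf{f})$ is trivial in $G$.
This proves (1).
By Step 2, every relation required in Step 1 arises in this way, which proves (2).
\end{proof}

\section{The Finitely Presented Simple Group}
\label{sec:S}

\subsection{Definition of \texorpdfstring{$S_M$}{SM}}

By Proposition~\ref{prop:G}(1), we can choose a finitely generated group $A\leq G_{U_1}$ that contains $G_V$ for some non-empty open set $V$.
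Take the pattern that Proposition~\ref{prop:pattern} provides for $A$ and $U_1$.
Let $J=\Phi/\langle\!\langle\mathcal{R}\rangle\!\rangle$ be its group and let $\pi\colon\Phi\to F(\Sigma)$ be as in Lemma~\ref{lem:J}.

All instances are trivial in $G$, so $\pi$ induces a homomorphism $\pi\colon J\to G_{U_1}$ whose image contains $A$.
Proposition~\ref{prop:G}(3) also gives an embedding $\iota\colon J\to G_{U_2}$.
For $j\in J$, put
\[ \hat{\jmath}=\pi^{(1)}(j)\,\iota^{(2)}(j). \]
These homeomorphisms form a group $\hat{J}$ with support in $\Omega$.

\begin{definition}
We put $\boldsymbol{P}=\langle G(p),\hat{J}\rangle$ and $\boldsymbol{S_M}=\langle G,\hat{J}\rangle$.
\end{definition}

By Subsection~\ref{sub:cubes}, the following relations hold for all $j,j'\in J$:
\begin{align}
v\hat{\jmath}v^{-1}&=\widehat{v\cdot j}\qquad\text{for }v\in\{x,y\},\label{eq:R1}\\
\hat{\jmath}&=\pi(j)\cdot\theta\hat{\jmath}\theta^{-1},\qquad[\pi(j'),\theta\hat{\jmath}\theta^{-1}]=1,\label{eq:R2}\\
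[\gamma,\hat{\jmath}]&=1\qquad\text{for each generator $\gamma\neq x,y,\theta$ of }\Lambda.\label{eq:R3}
\end{align}

On each compact subset of $M^*$, the map $\hat{\jmath}$ agrees with a finite product of conjugates under $\Lambda$ of elements of $\pi(J)$ and $\iota(J)$.
Thus it normalizes $G_{M^*}$.
Together with the relations above and Proposition~\ref{prop:G}(4), this gives $P=G_{M^*}\hat{J}\Lambda$.

The group $\Lambda$ permutes the cubes indexed by $O_2$ by translations.
For $j\neq1$, the map $\hat{\jmath}$ preserves each of these cubes and is non-trivial on it.
Hence, for $g\in G_{M^*}$ and $\gamma\in\Lambda$,
\begin{equation}
\label{eq:faithful}
g\hat{\jmath}\gamma\text{ is trivial near }p\quad\Longrightarrow\quad j=1.
\end{equation}
In particular $P_{M^*}=G_{M^*}$, so Proposition~\ref{prop:germs} applies to the pair $(G,P)$.

\subsection{A Finite Presentation}

\begin{theorem}
\label{thm:fp}
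The group $S_M$ is finitely presented.
\end{theorem}

\begin{proof}
Take a finite generating set of $G$ that includes $\Sigma$ and the generators of $\Lambda$, and add a letter $\hat{a}$ for each basis element $a$ of $\Phi$.
For $w\in\Phi$, let $\hat{w}$ be the corresponding word in the new letters.
Let $\Gamma$ be the free group on all of these generators.
In each step below we impose on $\Gamma$ finitely many relations that hold in $S_M$, and we keep the name $\Gamma$.

\emph{Step 1: the relations of $J$.}
Impose \eqref{eq:R1}, \eqref{eq:R2} and \eqref{eq:R3} for the basis elements of $\Phi$, reading each $\pi(a)$ as a word in $\Sigma$.
They then hold for all elements of $\Phi$.
For the first equation of \eqref{eq:R2}, this is because the second one makes its right-hand side multiplicative.
Impose also $\hat{w}=1$ for one word $w$ in each of the finitely many orbits that form $\mathcal{R}$.
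By \eqref{eq:R1}, $\hat{w}=1$ for all $w\in\mathcal{R}$.
Thus $j\mapsto\hat{\jmath}$ is a well-defined homomorphism $J\to\Gamma$.

\emph{Step 2: the relations of $G$.}
For $w\in\mathcal{R}$, equation \eqref{eq:R2} gives
\[ \pi(w)=\hat{w}\cdot\theta\hat{w}^{-1}\theta^{-1}=1\quad\text{in }\Gamma. \]
By Lemma~\ref{lem:J}(2), all instances of the pattern are therefore trivial in $\Gamma$.
By Propositions~\ref{prop:pattern} and~\ref{prop:global}, finitely many more relations yield all relations of $A$, and then all relations of $G$.
From now on we regard $G$ as a subgroup of $\Gamma$, on which $\Gamma\to S_M$ is injective.

\emph{Step 3: $\hat{J}$ normalizes $G_{M^*}$ in $\Gamma$.}
Consider the subgroup
\[ \mathcal{N}=\{g\in G_{M^*}\mid\hat{\jmath}g\hat{\jmath}^{-1}\in G_{M^*}\text{ in $\Gamma$, for all }j\in J\}. \]
If $\gamma$ is a generator of $\Lambda$ or the inverse of one, then \eqref{eq:R1}--\eqref{eq:R3} show that
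\begin{equation}
\label{eq:normal}
\gamma^{-1}\hat{J}\gamma\subseteq G_{M^*}\hat{J}\quad\text{in }\Gamma.
\end{equation}
Since $\Lambda$ normalizes $G_{M^*}$, it follows that $\Lambda$ normalizes $\mathcal{N}$.

By Lemma~\ref{lem:cocompact}, there is a compact set $K\subseteq M^*$ whose $\Lambda$-translates cover $M^*$.
Cover $K$ by finitely many open sets $Z$, each relatively compact in a chart contained in $M^*$.
We choose each $Z$ either to miss all cubes indexed by $O_1\cup O_2$ or to be a small neighborhood of one of them, so that $Z$ is invariant under $\hat{J}$.

By Proposition~\ref{prop:G}(1), $G_Z$ lies in a finitely generated subgroup of $G_{M^*}$.
For each generator $h$ of this subgroup and each letter $\hat{a}$, identify $\hat{a}h\hat{a}^{-1}$ and $\hat{a}^{-1}h\hat{a}$ with their values in $G$.
Then $\hat{a}^{\pm1}$ conjugates $G_Z$ into $G$, and hence into $G_Z$, as one sees by mapping to $S_M$.
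Thus $G_Z\leq\mathcal{N}$.

It follows that $G_{\gamma Z}\leq\mathcal{N}$ for all $\gamma\in\Lambda$.
The sets $\gamma Z$ cover $M^*$, so $\Fr_G(M^*)\leq\mathcal{N}$ by Corollary~\ref{cor:frag}.
By Proposition~\ref{prop:G}(4), only finitely many further elements $h$ are needed to generate $G_{M^*}$.
Imposing the same relations for them completes this step.

\emph{Step 4: the relations of $P$.}
By Step 3 and \eqref{eq:normal}, the subgroup $\langle G(p),\hat{J}\rangle$ of $\Gamma$ equals $G_{M^*}\hat{J}\Lambda$.
If one of its elements acts trivially on $M$, then it lies in $G$ by \eqref{eq:faithful}, so it is trivial.
We may therefore regard $P$ as a subgroup of $\Gamma$.

\emph{Step 5: commutation at distinct points.}
Choose a chart $U\ni p$ and $g_0\in B$ with $g_0U\cap U=\emptyset$.
Let $Z$ be a relatively compact open neighborhood of $p$ in $U$.
The group $P/G_{M^*}$ is finitely generated, so by Proposition~\ref{prop:germs}(1) the group $P_Z$ is generated by $G_{M^*}\cap G_Z$ and finitely many further elements.
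By Proposition~\ref{prop:G}(1), $P_Z$ thus lies in a finitely generated subgroup $H\leq\Gamma$ that acts with support in $U$.
Impose $[H,g_0Hg_0^{-1}]=1$, which takes finitely many relations.
Now $\Gamma\to S_M$ is an isomorphism by Proposition~\ref{prop:germs}(2).
\end{proof}

\subsection{Simplicity}

\begin{theorem}
\label{thm:simple}
The group $S_M$ is simple.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:J}(3) and \eqref{eq:R1}, the commutator subgroup of $S_M$ contains $\hat{J}$.
By \eqref{eq:R2}, it contains $\pi(j)=[\hat{\jmath},\theta]$ for all $j\in J$, so it contains $A$.
Every element of $G$ with support in a chart is conjugate into $A$, and these elements generate $G$.
Hence $S_M$ is perfect.
It is generated by elements supported in charts, so Lemma~\ref{lem:simple} applies.
\end{proof}

The presentation of Theorem~\ref{thm:fp} passes through Higman's embedding theorem and is far from explicit.
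Our argument also gives no information about higher finiteness properties.

\begin{question}
Does $\Homeo_0(S^2)$ have a dense simple subgroup of type $F_\infty$?
\end{question}

\section{Density}
\label{sec:density}

\subsection{Manifolds}
\label{sub:dense}

Since $S_M$ is generated by elements supported in charts, it lies in $\Homeo_0(M)$ by the Alexander trick.

\begin{theorem}
\label{thm:dense}
If $n\neq4$, then $S_M$ is dense in $\Homeo_0(M)$.
\end{theorem}

\begin{proof}
It suffices to show that $B$ is dense.
By \cite[Corollary 1.3]{EK}, $\Homeo_0(M)$ is generated by homeomorphisms supported in charts.
Such a homeomorphism is isotopic to the identity with compact support in its chart.
It is therefore a uniform limit of PL homeomorphisms supported in that chart.
For $n\leq3$ this is the PL approximation theorem \cite{Moi}.
For $n\geq5$ it follows from the relative form of the theorem that concordant PL structures are isotopic by an arbitrarily small isotopy \cite[Essay I, Theorem 4.1]{KS}.
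By Lemma~\ref{lem:perturb}, the approximations can be taken rational.
\end{proof}

\subsection{The Sierpi\'nski Carpet}
\label{sub:carpet}

Let $M=S^2$ and let $\mathcal{Q}$ be its countable set of rational points.
Each $q\in\mathcal{Q}$ has a neighborhood that is a cone over a rational polygon $L_q$.
For a finite set $Y\subseteq\mathcal{Q}$, let $M_Y$ be the compact surface obtained by replacing each $q\in Y$ with the circle $L_q$ of directions at $q$.
Let $\mathcal{S}$ be the inverse limit of the $M_Y$.

The space $\mathcal{S}$ is a Sierpi\'nski carpet.
Indeed, capping the boundary circles with discs gives an inverse system of spheres whose bonding maps collapse discs.
Its limit is a sphere by \cite{Bro}.
In this sphere the discs are disjoint, their diameters tend to zero and their union is dense, so Whyburn's characterization \cite{Why} applies.

The circles $L_q$ are exactly the non-separating simple closed curves of $\mathcal{S}$, so every homeomorphism of $\mathcal{S}$ permutes them and induces a homeomorphism of $M$.
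Let $\Homeo_+(\mathcal{S})$ be the index-two subgroup of those that preserve the orientation of $M$.

\begin{theorem}
\label{thm:carpet}
The group $S_{S^2}$ embeds as a dense subgroup of $\Homeo_+(\mathcal{S})$.
\end{theorem}

\begin{proof}
Since $p\notin\mathcal{Q}$, the elements of $B$ and $\Lambda$ preserve $\mathcal{Q}$ and are rational near each of its points.
The same is then true of $G$, of $\hat{J}$ and of $S_{S^2}$.
PL maps are conical near each point, so the action of $S_{S^2}$ lifts to a faithful action on $\mathcal{S}$.

Let $h\in\Homeo_+(\mathcal{S})$, let $Y\subseteq\mathcal{Q}$ be finite, and let $Y'$ be the preimage of $Y$ under the induced map of $M$.
Then $h$ induces a homeomorphism $h_Y\colon M_{Y'}\to M_Y$.
By the definition of the inverse limit, it suffices to approximate $h_Y$ uniformly by lifts of elements of $B$ that map $Y'$ to $Y$.

The cone neighborhoods provide collars of the boundaries of both surfaces.
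Push the surfaces slightly inward along these collars, transport $h_Y$ by these pushes, and extend it as a product over the thin collars that have been freed.
This changes $h_Y$ as little as we like.
By a further small change inside the collars, we may assume that its boundary maps are rational homeomorphisms between the polygons, and that it is a product near the boundary.

The induced homeomorphism of $M$ is now a rational cone near each point of $Y'$.
By the relative PL approximation theorem \cite{Moi} and Lemma~\ref{lem:perturb}, it is a uniform limit of rational homeomorphisms that agree with it on a fixed neighborhood of $Y'$.
Their lifts give the required approximations.
They belong to $B$, because orientation-preserving PL homeomorphisms of $S^2$ are PL isotopic to the identity.
\end{proof}

Theorems~\ref{thm:fp}, \ref{thm:simple}, \ref{thm:dense} and~\ref{thm:carpet} together prove the Main Theorem.
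The following cases are not covered by our argument.

\begin{question}
Is there a dense finitely presented simple subgroup in $\Homeo_0(S^4)$, or in the homeomorphism group of the Menger curve?
Can $\Homeo_0(M)$ have one when $\pi_1(\PL(M))$ is not finitely generated?
\end{question}

\begin{thebibliography}{BHM24}

\bibitem[Bar89]{Bar} D.~A. Barrington, \emph{Bounded-width polynomial-size branching programs recognize exactly those languages in $NC^1$}, J. Comput. System Sci. 38 (1989), 150--164.

\bibitem[Bar03]{Bart} L. Bartholdi, \emph{Endomorphic presentations of branch groups}, J. Algebra 268 (2003), 419--443.

\bibitem[BF19]{BF} J. Belk and B. Forrest, \emph{Rearrangement groups of fractals}, Trans. Amer. Math. Soc. 372 (2019), 4509--4552.

\bibitem[BHM24]{BHM} J. Belk, J. Hyde and F. Matucci, \emph{Finite germ extensions}, preprint, 2024.

\bibitem[Bey77]{Bey} W.~M. Beynon, \emph{On rational subdivisions of polyhedra with rational vertices}, Canad. J. Math. 29 (1977), 238--242.

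\bibitem[Bro60]{Bro} M. Brown, \emph{Some applications of an approximation theorem for inverse limits}, Proc. Amer. Math. Soc. 11 (1960), 478--483.

\bibitem[BIP08]{BIP} D. Burago, S. Ivanov and L. Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. 52 (2008), 221--250.

\bibitem[CF06]{CF} D. Calegari and M.~H. Freedman, \emph{Distortion in transformation groups}, with an appendix by Y. de Cornulier, Geom. Topol. 10 (2006), 267--293.

\bibitem[CFP96]{CFP} J.~W. Cannon, W.~J. Floyd and W.~R. Parry, \emph{Introductory notes on Richard Thompson's groups}, Enseign. Math. 42 (1996), 215--256.

\bibitem[EK71]{EK} R.~D. Edwards and R.~C. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971), 63--88.

\bibitem[Eps70]{Eps} D.~B.~A. Epstein, \emph{The simplicity of certain groups of homeomorphisms}, Compositio Math. 22 (1970), 165--173.

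\bibitem[HW65]{HW} A. Haefliger and C.~T.~C. Wall, \emph{Piecewise linear bundles in the stable range}, Topology 4 (1965), 209--214.

\bibitem[Hat76]{Hat} A. Hatcher, \emph{Homeomorphisms of sufficiently large $P^2$-irreducible $3$-manifolds}, Topology 15 (1976), 343--347.

\bibitem[Hig61]{Hig} G. Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A 262 (1961), 455--475.

\bibitem[Hud66]{Hud} J.~F.~P. Hudson, \emph{Extending piecewise-linear isotopies}, Proc. London Math. Soc. 16 (1966), 651--668.

\bibitem[HZ64]{HZ} J.~F.~P. Hudson and E.~C. Zeeman, \emph{On combinatorial isotopy}, Publ. Math. IH\'ES 19 (1964), 69--94.

\bibitem[KS77]{KS} R.~C. Kirby and L.~C. Siebenmann, \emph{Foundational Essays on Topological Manifolds, Smoothings, and Triangulations}, Ann. of Math. Stud. 88, Princeton University Press, 1977.

\bibitem[LRM18]{LRM} F. Le Roux and K. Mann, \emph{Strong distortion in transformation groups}, Bull. Lond. Math. Soc. 50 (2018), 46--62.

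\bibitem[Mat71]{Mat} J.~N. Mather, \emph{The vanishing of the homology of certain groups of homeomorphisms}, Topology 10 (1971), 297--298.

\bibitem[Mih58]{Mih} K.~A. Mihailova, \emph{The occurrence problem for direct products of groups}, Dokl. Akad. Nauk SSSR 119 (1958), 1103--1105.

\bibitem[Moi77]{Moi} E.~E. Moise, \emph{Geometric Topology in Dimensions $2$ and $3$}, Grad. Texts in Math. 47, Springer, 1977.

\bibitem[Ner23]{Ner} Yu.~A. Neretin, \emph{On the group of homeomorphisms of the Basilica}, preprint, 2023.

\bibitem[NN59]{NN} B.~H. Neumann and H. Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. 34 (1959), 465--479.

\bibitem[OAI26]{OAI} OpenAI, \emph{Finite algebraic envelopes and the Boone--Higman conjecture}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[PT24]{PT} D. Perego and M. Tarocchi, \emph{Eventually self-similar groups acting on fractals}, arXiv:2412.04138.

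\bibitem[RS72]{RS} C.~P. Rourke and B.~J. Sanderson, \emph{Introduction to Piecewise-Linear Topology}, Springer, 1972.

\bibitem[Sco70]{Sco} G.~P. Scott, \emph{The space of homeomorphisms of a $2$-manifold}, Topology 9 (1970), 97--109.

\bibitem[Tar23]{Tar} M. Tarocchi, \emph{On Thompson groups for Wa\.zewski dendrites}, arXiv:2310.14660.

\bibitem[Thu74]{Thu} W. Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. 80 (1974), 304--307.

\bibitem[Why58]{Why} G.~T. Whyburn, \emph{Topological characterization of the Sierpi\'nski curve}, Fund. Math. 45 (1958), 320--324.

\end{thebibliography}

\end{document}
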